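\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Har}{\mathscr{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bl}{\bar{\lambda}}
\newcommand{\bm}{\bar{\mu}}
\newcommand{\om}[1]{\operatorname{#1}}
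\newcommand{\IC}{\operatorname{IC}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}

\begin{document}

\title{Equivariant Instantons over Lens Space Cylinders and Affine Weight Multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for every simply connected almost simple group $G$ and every $k$, that the intersection cohomology of an Uhlenbeck space of $G$-instantons on $\R^4/C_k$ has the dimension of a weight space of the Langlands dual affine group. This is the ungraded form of a conjecture of Braverman and Finkelberg. We also prove their conjecture that the underlying moduli spaces are connected, and show that connectedness fails for all non-cyclic binary polyhedral groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The instantons on the cylinder over a spherical space form $S^3/\Gamma$ are the flow lines from which its Floer homology is built. For the structure group $\om{SU}(2)$ they are understood in detail through the work of Kronheimer, Austin \cite{Aus90,Aus95} and Helle \cite{Hel22}. The method is to regard a flow line as a $\Gamma$-invariant instanton on $S^4$, to label it by its charge and the representations $\alpha,\beta$ over the two poles, and to describe it by equivariant ADHM data. The representation $\Har$ carrying these data is determined by the charge and the equation
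\begin{equation}\label{Intro-Index}
(2-Q)\Har=\alpha-\beta
\end{equation}
in the representation ring of $\Gamma$, where $Q$ is the standard representation. In this paper we apply the method to an arbitrary structure group, and to a problem from geometric representation theory.

Let $G$ be a simply connected almost simple complex group and let $\Gamma=C_k\subset\om{SU}(2)$ be cyclic of order $k$. The three labels of an invariant instanton can be recorded as a pair $\lambda,\mu$ of dominant level $k$ coweights of the affine Kac--Moody group of $G$. Let $\MM^\lambda_\mu$ be the moduli space of framed invariant instantons with these labels. Its Uhlenbeck closure $\UU^\lambda_\mu$ is an affine cone, whose vertex we denote by $0$. Braverman and Finkelberg \cite{BF10} proposed these cones as the transversal slices of a double affine Grassmannian. They conjectured that $\MM^\lambda_\mu$ is connected, and that the stalk at $0$ of the intersection complex of $\UU^\lambda_\mu$ computes the $q$-analogue of the multiplicity of $\mu$ in $L(\lambda)$, the integrable representation of the Langlands dual affine group with highest weight $\lambda$.

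We have two main results. The first, Theorem \ref{Main-Theorem}, is that the stalk is concentrated in even degrees and that
\begin{equation}\label{Intro-Main}
\dim \IC(\UU^\lambda_\mu)_0=\dim L(\lambda)_\mu
\end{equation}
for all $G$, $k$, $\lambda$ and $\mu$. In particular, an instanton with the given labels exists if and only if $\mu\leq\lambda$. The second, Theorem \ref{Connected-Theorem}, is that $\MM^\lambda_\mu$ is connected. Formula \eqref{Intro-Main} is the multiplicity conjecture at $q=1$. We do not determine the dimensions of the individual graded pieces of the stalk.

Several cases were known. The paper \cite{BF10} treats level one, using the calculations of \cite{BFG06}, and the case where $k$ is so large that $\UU^\lambda_\mu$ is a slice in the ordinary affine Grassmannian. For $G=\om{SL}_n$ the moduli spaces are quiver varieties. There \eqref{Intro-Main} follows from Nakajima's work and level--rank duality \cite{BF10,Nak09}, and connectedness from a theorem of Crawley-Boevey \cite{CB01}. For $k=1$ connectedness is proved in \cite{BFG06}. Bouthier and Vasserot \cite{BV25} have recently constructed a Satake equivalence for affine groups using sheaves on an $\infty$-stack. As far as we know, their sheaves have not been compared with the intersection complexes of the Uhlenbeck spaces, and both of our results were open for general $k$ outside type $A$.

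The proof of \eqref{Intro-Main} has two halves. In the first we show that the left hand side counts the half-dimensional components of an attracting set $A^\lambda_\mu\subset\MM^\lambda_\mu$. This is the strategy of Mirkovi\'c and Vilonen \cite{MV07}, which was brought to Uhlenbeck spaces for $k=1$ in \cite{BFN16}. The usual argument needs a group whose orbits are the strata. We replace it by vector fields written in the ADHM data of a faithful representation, so no ADHM description for $G$ itself is required. In the second half we identify the points of $A^\lambda_\mu$ over a finite field with a set of cosets in a $p$-adic loop group. These cosets have been counted by Gaussent and Rousseau \cite{GR08,GR14} and through the affine Macdonald formula \cite{BKP16,BPGR19}. Dictionaries of this kind between loop groups and bundles on surfaces go back to \cite{BK11,BFK12}. The delicate point is to match the charge of an instanton with the central coordinate of a double coset, and this is done by equation \eqref{Intro-Index} for the adjoint bundle.

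\subsection{Organization of Paper}
Section $2$ defines the moduli spaces and solves the index equation. Section $3$ expresses the stalk in terms of the attracting set, and section $4$ counts the points of that set and completes the proof of \eqref{Intro-Main}. Connectedness is proved in section $5$, which is independent of section $4$. Appendix $A$ exhibits a disconnected moduli space for each non-cyclic finite subgroup of $\om{SU}(2)$.

\section{Equivariant Bundles and Affine Coweights}
We work with framed holomorphic bundles in place of instantons, as we may by \cite{Don84}. In this section we fix the labels of the moduli spaces and calculate their dimensions.

\subsection{Conventions}
The group $G$ has Lie algebra $\fg$, Borel subgroup $TN$, coroot lattice $\Lambda$, highest root $\vartheta$, half sum of positive roots $\bar\rho$ and dual Coxeter number $h^\vee$. The invariant form on $\Lambda$ is normalized by $(\vartheta^\vee,\vartheta^\vee)=2$, so that $\sum_{\alpha>0}\pair{\alpha}{\nu}^2=h^\vee(\nu,\nu)$.

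Let $\widehat G$ be the Kac--Moody central extension of the loop group $G[t^{\pm1}]$ and let $\mathbf G$ be its semidirect product with the loop rotations. A coweight of $\mathbf G$ is a triple $\lambda=(k,\bl,l)\in\Z\times\Lambda\times\Z$, whose entries refer to the rotations, the torus $T$ and the center. The root $\alpha+n\delta$ takes the value $\pair{\alpha}{\bl}+nk$ on it, and the affine simple coroot is $(0,-\vartheta^\vee,1)$. For $\mu=(k,\bm,m)$ the height of $\lambda-\mu$ is
\[ \pair{\rho}{\lambda-\mu}=\pair{\bar\rho}{\bl-\bm}+h^\vee(l-m). \]
We write $\mu\leq\lambda$ if $\lambda-\mu$ is a sum of simple coroots. The level $k\geq1$ is fixed throughout, and $\lambda$ and $\mu$ are dominant, which means that $\pair{\alpha}{\bl}$ and $\pair{\alpha}{\bm}$ lie in $[0,k]$ for all $\alpha>0$. Restriction to the group $\Gamma=C_k$ of $k$'th roots of unity is a bijection from the set of such $\bl$ to the set of conjugacy classes of homomorphisms $\Gamma\to G$.

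\subsection{The Moduli Spaces}
Let $S=\PP^1\times\PP^1$ have coordinates $(x,y)$, and let $D_\infty$ be the union of the lines $x=\infty$ and $y=\infty$. A framed bundle is a bundle on $S$ with a trivialization over $D_\infty$. A $G$-bundle $E$ has charge $a$ if $c_2(\ad E)=2h^\vee a$. The framed $G$-bundles of charge $a$ form a smooth variety with tangent space
\[ \Har(E)=H^1(S,\ad E(-D_\infty)), \]
and the other cohomology groups of $\ad E(-D_\infty)$ vanish. Framing along a line in $\PP^2$ gives the same variety \cite{BFG06}. Let $\Gamma$ act on $S$ by $\gamma(x,y)=(\gamma x,\gamma^{-1}y)$.

\begin{definition}\label{Def-Moduli}
The space $\MM^\lambda_\mu$ consists of the $\Gamma$-equivariant framed $G$-bundles for which $\Gamma$ acts on the framing by $\bm$, on the fiber over the origin by a conjugate of $\bl$, and whose charge is
\begin{equation}\label{Charge}
a=k(l-m)+\tfrac12(\bl,\bl)-\tfrac12(\bm,\bm).
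\end{equation}
\end{definition}

This is a union of components of a fixed point set of $\Gamma$, so it is smooth with tangent space $\Har(E)^\Gamma$. Given $\mu$ and an equivariant bundle, we may use \eqref{Charge} to define a rational number $l$, and hence a label $\lambda$. The next lemma holds in this generality, and over any field containing $k$ distinct $k$'th roots of unity.

\begin{lemma}\label{Index-Lemma}
If $E$ has labels $\lambda,\mu$, then $\dim\Har(E)^\Gamma=2\pair{\rho}{\lambda-\mu}$.
\end{lemma}
\begin{proof}
Put $\Har=\Har(E)$. The vector bundle $\ad E$ is the cohomology of an equivariant ADHM monad, whose fiber over the origin is $\Har\to (Q\otimes\Har)\oplus\fg\to\Har$. This gives equation \eqref{Intro-Index} in the form
\[ (2-Q)\Har=\fg_{\bm}-\fg_{\bl}, \]
where the subscript indicates the action of $\Gamma$ (compare \cite[Lemma~4.4]{Hel22}). Write $Q=\chi+\chi^{-1}$ and $\Delta_j=\sum_{|i|<j}(j-|i|)\chi^i$. Then $(2-Q)\Delta_j=2-\chi^j-\chi^{-j}$ and $\dim\Delta_j=j^2$, while $\dim\Delta_j^\Gamma=j$ for $0\leq j\leq k$. The kernel of $2-Q$ is spanned by the regular representation $R$ \cite[Lemma~4.5]{Hel22}, so
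\[ \Har=\sum_{\alpha>0}\left(\Delta_{\pair{\alpha}{\bl}}-\Delta_{\pair{\alpha}{\bm}}\right)+cR \]
for some $c$. Comparing dimensions gives $2h^\vee a=h^\vee(\bl,\bl)-h^\vee(\bm,\bm)+ck$, that is, $c=2h^\vee(l-m)$. The invariant part has dimension $\pair{2\bar\rho}{\bl-\bm}+c$.
\end{proof}

\section{The Uhlenbeck Space and Its Attracting Set}
The aim of this section is Proposition \ref{Stalk-Proposition}, which reduces the calculation of the stalk to a count of components. We abbreviate $\MM=\MM^\lambda_\mu$ and assume that it is nonempty.

\subsection{ADHM Coordinates}
Fix a faithful representation $G\subset\om{SL}(V)$. Let $M_0$ be the affine quotient of the space of ADHM data $(B_1,B_2,I,J)$, $[B_1,B_2]+IJ=0$, with framing space $V$ and the charge of the vector bundles $V_E$, $E\in\MM$. We use the following standard facts \cite{Nak99}.
\begin{enumerate}[label=(\alph*)]
\item A point of $M_0$ is a pair $(E',Z)$ consisting of a framed vector bundle and an effective $0$-cycle in $\C^2$ which makes up the missing charge. Dilations of $\C^2$ contract $M_0$ to a vertex $0$.
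\item The variety $M_0$ is Poisson. Each symplectic leaf is the product of a space of framed bundles and a space of cycles with given multiplicities. On the first factor the form is given by the cup product and the trace.
\item There is a symplectic resolution $M\to M_0$, projective and equivariant for the torus actions, which is an isomorphism over the open set where $Z=0$. Its fiber over $0$ is isotropic.
\end{enumerate}

A framed bundle $E$ is trivial on all but finitely many vertical lines $x=\om{const}$. The exceptions are called jumping lines, and they lie over the eigenvalues of $B_1$. On the union of the other vertical lines the framing extends to a unique frame $\tau_1$. The horizontal lines give a frame $\tau_2$ in the same way. Define $g_E$ by $\tau_1=\tau_2g_E$ and expand it at $(\infty,\infty)$. The monad gives
\[ g_E=1+J(y-B_2)^{-1}(x-B_1)^{-1}I, \]
so $g_E-1$ is a series in the monomials $x^{-i}y^{-j}$ with $i,j\geq1$. Its coefficients are regular functions on $M_0$, and at $(E',Z)$ they are the coefficients of $g_{E'}$.

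\begin{lemma}\label{g-Lemma}
The map $E\mapsto g_E$ is injective, also on tangent spaces. A framed vector bundle comes from a framed $G$-bundle, necessarily unique, if and only if $g_E$ takes values in $G$.
\end{lemma}
\begin{proof}
The domains of $\tau_1$ and $\tau_2$ cover all but finitely many points of $S$, and $g_E$ is the transition function. Isomorphisms extend across a finite set, also in first order families. So do reductions to $G$, because $\om{SL}(V)/G$ is affine.
\end{proof}

Thus $\MM$ is a closed subvariety of the open set $\{Z=0\}$. We let $\UU=\UU^\lambda_\mu$ be its closure in $M_0$. By \cite{BFG06} (see also \cite[Section~2]{BFN16}) this agrees with the space of \cite{BF10} up to a finite bijection, which does not affect the intersection complex. We write $\IC$ for this complex, shifted so as to be perverse.

If $(E',Z)\in\UU$, then $E'$ is an equivariant $G$-bundle by Lemma \ref{g-Lemma}, and $Z=n_0\cdot0+\sum_{i=1}^rn_i\Gamma p_i$ for distinct orbits $\Gamma p_i\subset\C^2-\{0\}$. By a \emph{stratum} we mean a product $\MM'\times\mathcal Z\subset M_0$, where $\MM'$ is a connected component of a space of equivariant framed $G$-bundles and $\mathcal Z$ is the $2r$-dimensional space of cycles with given $n_0,\dots,n_r$. There are finitely many strata.

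\subsection{Homogeneity of the Strata}

\begin{proposition}\label{Strata-Proposition}
Let $Y\subset\UU$ be a closed subvariety preserved by the local flow of every algebraic vector field on $\UU$. Then $Y$ is a union of strata. This applies to $\UU$ itself and to the support of each cohomology sheaf of $\IC$.
\end{proposition}
\begin{proof}
We construct vector fields on $\UU$ which move the two factors of a stratum.

Write $\mathfrak{sl}(V)=\fg\oplus\fg^\perp$. At a $G$-bundle $E'$ the tangent space to the framed vector bundles is the symplectically orthogonal sum of $\Har(E')$ and $H^1(\fg^\perp_{E'}(-D_\infty))$. In particular the form is nondegenerate on $\MM'$. For $\xi\in\fg$ let $f$ be a coefficient of the series $\om{tr}(\xi\log g)$. This is a regular function on $M_0$. A tangent vector in the second summand changes $g$ by an element $g^{-1}\delta g$ with values in $\fg^\perp$. As $\fg^\perp$ is stable under $\ad\fg$, the change in $\log g$ also has values in $\fg^\perp$, so $df$ vanishes on this summand. The Hamiltonian vector field of $f$ therefore lies in $\Har(E')$. If $f$ is $\Gamma$-invariant, the field is tangent to every $\MM'$, and it does not move $Z$. Being tangent to $\MM$, it restricts to $\UU$. By Lemma \ref{g-Lemma} the differentials of the invariant $f$ span the cotangent spaces of $\MM'$, so these fields span the tangent spaces. Hence $(E',Z)\in Y$ implies $\MM'\times\{Z\}\subset Y$.

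Next, for a polynomial $p$ consider the shear $y\mapsto y+x^{2k-1}p(x^k)$. It commutes with $\Gamma$, and it acts on $M_0$ by the same substitution in $B_1$ and $B_2$. On bundles it acts by the corresponding automorphism of $\C\times\PP^1$, which fixes the line $y=\infty$ and preserves the frame $\tau_1$. It therefore takes $G$-bundles to $G$-bundles. These shears, and those with $x$ and $y$ interchanged, are flows of vector fields on $\UU$ which preserve each $\MM'$. It remains to see that the group they generate is transitive on $\mathcal Z$. A generic shear of the first kind makes the numbers $y(p_i)^k$ distinct and nonzero. One of the second kind then does the same for the $x(p_i)^k$. At such a configuration the shears move all $2r$ coordinates independently. So every orbit is open, and $\mathcal Z$ is connected.
\end{proof}

\subsection{Hyperbolic Localization}
Consider the positive real affine roots $\alpha+n\delta$ which vanish on $\mu$. They are spanned by a proper subset of the simple roots, so there is a regular cocharacter $\eta_0$ of $T$ with $\pair{\alpha}{\eta_0}>0$ for all of them. Let $N_\mu\subset G$ be the unipotent group generated by the root subgroups of these $\alpha$. It is a maximal unipotent subgroup of the centralizer of $\bm(\Gamma)$.

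Choose $b>\max_\alpha|\pair{\alpha}{\eta_0}|$. Let $\epsilon\in\C^*$ act on $\C^2$ by $(\epsilon^{-b}x,\epsilon^by)$ and on the framing by $\eta_0(\epsilon)$. This defines an action $\eta$ on $M_0$, $M$ and $\UU$ which preserves the symplectic forms. It multiplies the component of $\log g$ along $\fg_\alpha x^{-i}y^{-j}$, where we allow $\alpha=0$, by $\epsilon$ to the power
\begin{equation}\label{Weights}
b(j-i)+\pair{\alpha}{\eta_0}.
\end{equation}
Let $A^\pm\subset\UU$ be the closed set of points which tend to the vertex as $\epsilon^{\pm1}\to0$.

\begin{lemma}\label{Half-Dimension}
The vertex is the only fixed point of $\eta$ in $\UU$, and $\dim(A^\pm\cap\mathcal S)\leq\frac12\dim\mathcal S$ for each stratum $\mathcal S$.
\end{lemma}
\begin{proof}
If $(E',Z)$ is fixed, then $Z$ is supported at the origin, and $g_{E'}$ takes values in $T$ by \eqref{Weights}. So $E'$ is induced from a framed $T$-bundle and is trivial.

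A point $(E',Z)$ lies in $A^+$ only if $Z$ lies on the $y$-axis, which is a condition of codimension $r$ in $\mathcal Z$, and $E'$ tends to the vertex of its own ADHM space. It suffices to show that the set of such $E'$ is isotropic in $\MM'$. Each of its components has a dense smooth open subset $Y$ contained in one Bia\l ynicki-Birula cell of the resolution. The symplectic form is invariant, so on the cell it is pulled back along the limit map. This map sends $Y$ into the fiber over the vertex, which is isotropic. The argument for $A^-$ is the same.
\end{proof}

\begin{proposition}\label{Stalk-Proposition}
Let $\dim\MM=2d$. The stalk $\IC_0$ is concentrated in even degrees, and its dimension is the number of $d$-dimensional irreducible components of $A^+\cap\MM$.
\end{proposition}
\begin{proof}
Let $\mathcal S\subset\UU-\MM$ be a stratum. If $\mathcal H^{-j}(\IC)$ is nonzero at some point of $\mathcal S$, then its support contains $\mathcal S$ by Proposition \ref{Strata-Proposition}, and the support condition gives $\dim\mathcal S<j$. By Lemma \ref{Half-Dimension} it follows that $H^i_c(A^\pm\cap\mathcal S,\IC)=0$ for $i\geq0$. The same lemma gives $H^i_c(A^\pm\cap\MM,\IC)=0$ for $i>0$. Hence $H^i_c(A^\pm,\IC)=0$ for $i>0$. By Braden's theorem \cite{Bra03} and Verdier duality, $H^i_c(A^+,\IC)$ is dual to $H^{-i}_c(A^-,\IC)$. Both are therefore concentrated in degree $0$.

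Consider the exact sequence
\[ H^{-1}_c(A^+-\MM,\IC)\to H^{2d}_c(A^+\cap\MM,\Q)\to H^0_c(A^+,\IC)\to0 . \]
As a Hodge module $\IC$ is pure of weight $2d$ \cite{Sai90}, so the first term has weights less than $2d$. The second is pure of weight $2d$, with a basis given by the $d$-dimensional components. The first map must vanish, and these components give a basis of $H^0_c(A^+,\IC)$.

Finally, we compare with the stalk using $\eta$-equivariant cohomology, a module over $\Q[\hbar]$ with $|\hbar|=2$. The stalk is pure because the dilations contract $\UU$ to $0$, so its equivariant cohomology is $\IC_0\otimes\Q[\hbar]$. That of $H^*_c(A^+,\IC)$ is $H^0_c(A^+,\IC)\otimes\Q[\hbar]$. Since $A^+-\{0\}$ has no fixed points, restriction to $0$ becomes an isomorphism of graded modules when $\hbar$ is inverted. Both assertions follow.
\end{proof}

\subsection{Equations for the Attracting Set}
Put $z=xy$ and $t=y^{-k}$, so that $x^{-i}y^{-j}=z^{-i}y^{i-j}$. For a ring $R$ define
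\begin{align*}
P_\mu(R)&=\{g\in G(R[[y^{-1}]]):\ g(\gamma^{-1}y)=\bm(\gamma)g(y)\bm(\gamma)^{-1}\text{ for }\gamma\in\Gamma,\ \ g|_{y=\infty}\in N_\mu(R)\},\\
\overline U(R)&=\{h\in G(R[[t]]):\ h|_{t=0}\in N(R)\}.
\end{align*}
The equivariance condition allows $\fg_\alpha y^{-j}$ exactly when $j=\pair{\alpha+n\delta}{\mu}$ for some $n$, and conjugation by $y^{\bm}$ takes this space to $\fg_\alpha t^n$. As $\mu$ is dominant, the spaces which occur in $P_\mu$ correspond to the positive affine roots. Both groups are pro-unipotent, so we obtain
\begin{equation}\label{Conjugation}
y^{\bm}P_\mu(R)y^{-\bm}=\overline U(R).
\end{equation}

\begin{definition}
Let $A^\lambda_\mu$ be the closed subvariety of $\MM^\lambda_\mu$ on which $g_E\in P_\mu(\C[[z^{-1}]])$. For such $E$ put $n_E=y^{\bm}g_Ey^{-\bm}$.
\end{definition}

\begin{lemma}\label{Attracting-Lemma}
If $E\in A^\lambda_\mu$, then $x=0$ is the only possible vertical jumping line and $g_E\in P_\mu(\C[z^{-1}])$. Moreover, $A^\lambda_\mu=A^+\cap\MM$.
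\end{lemma}
\begin{proof}
Only monomials with $i\leq j$ occur in $g_E$, so the coefficient of each $y^{-j}$ is a polynomial in $x^{-1}$. Thus $\tau_1=\tau_2g_E$ is regular along the line $y=\infty$ away from $x=0$. Its poles are vertical lines, so the only possible pole is $x=0$. This pole has finite order, which bounds the exponents $i$. The first sentence follows, and the argument works over any field.

By \eqref{Weights}, the equivariant series $g_E$ tends to $1$ under $\eta$ if and only if it lies in $P_\mu(\C[[z^{-1}]])$. Hence $A^+\cap\MM\subset A^\lambda_\mu$. Conversely, if $E\in A^\lambda_\mu$, then $g$ tends to $1$, the matrix $B_1$ is nilpotent, and the eigenvalues of $B_2$ tend to $0$. By (a), the vertex is the only point of $M_0$ at which $g=1$ and both matrices are nilpotent. Finitely many coefficients of $g$ and the two characteristic polynomials therefore define a finite map on the cone $M_0$. It follows that $E$ tends to the vertex.
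\end{proof}

\section{Counting the Points of the Attracting Set}
In this section $\F=\F_q$ is a finite field with $q\equiv1\pmod k$, and we put $\OO=\F[[z]]$ and $F=\F((z))$. The definitions of $g_E$ and $A^\lambda_\mu$ make sense over $\F$. We fix $\mu$ and let $\mathcal A$ be the set of equivariant framed bundles over $\F$, of any charge and any type at the origin, with $g_E\in P_\mu(\F[[z^{-1}]])$.

\subsection{Double Cosets in the Loop Group}
Let $K=\mathbf G(\OO)$ and $U(R)=\{h\in G(R[t]):h|_{t=0}\in N(R)\}$. We regard $U(F)$ as a subgroup of $\mathbf G(F)$ by the standard splitting of $\widehat G$ over $G[t]$. Then $K\cap U(F)=U(\OO)$. For a coweight $\lambda$ we write $z^\lambda\in\mathbf G(F)$ for its value at $z$. The following theorem is our input from the theory of $p$-adic loop groups.

\begin{theorem}[\cite{GR08,GR14,BKP16,BPGR19}]\label{Coset-Theorem}
Let $\mu$ be dominant of level $k\geq1$. Each element of $U(F)z^\mu$ lies in $Kz^\lambda K$ for a unique dominant $\lambda$ of level $k$. The set
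\[ C^\lambda_\mu=U(\OO)\backslash\{n\in U(F):nz^\mu\in Kz^\lambda K\}=K\backslash(Kz^\lambda K\cap KU(F)z^\mu) \]
is finite, and its cardinality is a polynomial in $q$ of the form
\[ |C^\lambda_\mu|=\dim L(\lambda)_\mu\cdot q^{\pair{\rho}{\lambda-\mu}}+\text{terms of lower degree}. \]
\end{theorem}

The leading term is obtained by setting $q^{-1}=0$ in the Macdonald formula for the Satake transform, which turns it into the Weyl--Kac character formula. In \cite{GR08} it appears as a number of Lakshmibai--Seshadri paths.

\subsection{From Bundles to Cosets}
Let $\widetilde S$ be the blow-up of $S$ at $(\infty,0)$ and $(0,\infty)$, with exceptional curves $D_1$ and $D_2$ respectively. The function $z$ is a morphism $\widetilde S\to\PP^1$ with sections $D_1$ and $D_2$, which are fixed by $\Gamma$. Put $\Sigma=\widetilde S/\Gamma$, and let $\Sigma_\OO$ be its base change to $\OO$. Apart from the image of the origin, $\Sigma_\OO$ is covered by the two charts
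\[ W_1=\om{Spec}\OO[s^{-1}]\supset D_1,\qquad W_2=\om{Spec}\OO[t]\supset D_2,\qquad s=x^k=z^kt, \]
which meet in $\om{Spec}F[t^{\pm1}]$.

Let $E\in\mathcal A$. The frames $f_1=\tau_1x^{\bm}$ and $f_2=\tau_2y^{-\bm}$ are $\Gamma$-invariant, and
\begin{equation}\label{Transition}
f_1=f_2\,n_Ez^{\bm}.
\end{equation}
Away from the fixed points of $\Gamma$ the bundle $E$ descends to $\Sigma$. We extend it across $D_1$ and $D_2$ by declaring $f_1$ and $f_2$ to be frames there, and call the result $E^\flat$. By Lemma \ref{Attracting-Lemma}, $f_1$ is a frame of $E^\flat$ on all of $W_1$.

\begin{proposition}\label{Bijection}
There is a bijection $\mathcal A\to U(\OO)\backslash U(F)$ which takes $E$ to the coset of those $n\in U(F)$ that lie in $\overline U(\OO)n_E$. On $W_1\cup W_2$ the bundle $E^\flat$ has transition function $nz^{\bm}$.
\end{proposition}
\begin{proof}
By \eqref{Transition}, $f_1$ trivializes $E^\flat$ on the generic fiber of $W_2$. A generically trivial bundle under a split group on the affine line over $\OO$ is trivial (see \cite[Section~3.6]{Ces22}). Choose a frame $f_2'$ on $W_2$ which agrees with $f_2$ at $t=0$, and write $f_1=f_2'nz^{\bm}$. Then $n\in G(F[t^{\pm1}])$ and $n\in\overline U(\OO)n_E$, so $n\in U(F)$. Its coset is well defined because $U(F)\cap\overline U(\OO)=U(\OO)$. The element $n_E$ is the only one in $\overline U(\OO)n$ which lies in $\overline U(\F[z^{-1}])$ and equals $1$ at $z=\infty$. So the map is injective by Lemma \ref{g-Lemma}.

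Conversely, let $n\in U(F)$ and put $g'=y^{-\bm}ny^{\bm}$. By \eqref{Conjugation} this lies in $G(F[y^{-1}])\cap P_\mu(F)$. Let $L\subset\widetilde S$ be the strict transform of the line $x=0$. Take the trivial bundle on $\widetilde S-L$, with frame $\tau$ and action $\bm$. Glue it to the trivial bundle on $\om{Spec}\OO[y^{-1}]$, with frame $\tau'$, by $\tau=\tau'g'$. This gives an equivariant bundle on the complement of the origin. It extends uniquely over the origin, a smooth point of a surface. It is trivial on $D_1$. On $D_2$ it is induced from the unipotent group $N_\mu$, so it is trivial there as well. It therefore descends to a bundle $E$ on $S$, which $\tau$ frames along $D_\infty$, and $\tau_1=\tau$.

The only pole of $\tau_1$ on $S$ is the line $x=0$, so $g_E\in G(\F[z^{-1}]((y^{-1})))$. Both $\tau_1$ and $\tau_2$ are frames at the generic point of $D_2$, so $g_E$ is regular at $y=\infty$. We have $g'=g_+g_E$ with $g_+=(\tau')^{-1}\tau_2\in G(\OO[[y^{-1}]])$. At $y=\infty$ this is a factorization of an element of $N_\mu(F)$ into a factor in $G(\OO)$ and a factor in $G(\F[z^{-1}])$ equal to $1$ at $z=\infty$. Such a factorization is unique, and one exists within $N_\mu$. Hence $g_E\in P_\mu(\F[z^{-1}])$ and $g_+\in P_\mu(\OO)$. Thus $E\in\mathcal A$, and $E$ is mapped to the coset of $n$.
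\end{proof}

\subsection{The Charge and the Central Extension}
To match the labels on the two sides we use determinant lines. For $h\in G(F[t^{\pm1}])$ glue the trivial $\fg$-bundles on $W_1$ and $W_2$ by $\om{Ad}h$, take the direct image on $\Sigma_\OO$, and twist by $-D_1$. This gives a coherent sheaf $\VV_h$, flat over $\OO$. Its determinant of cohomology $\mathcal D(h)$ is a free $\OO$-module of rank one. If $h\in G(F[t])$, then $\VV_h$ has no cohomology on the generic fiber, and $\mathcal D(h)\otimes F$ has a canonical generator. We choose the sign convention for $\mathcal D$ so that the valuation of this generator is
\[ \ell(h)=\om{length}H^1(\Sigma_\OO,\VV_h). \]

\begin{lemma}\label{Length-Lemma}
We have $\ell(z^{\bl})=\pair{2\bar\rho}{\bl}$ for every dominant $\lambda$ of level $k$. If $E\in\mathcal A$ corresponds to $n$, then
\[ \ell(nz^{\bm})=\pair{2\bar\rho}{\bm}+\dim\Har(E)^\Gamma. \]
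\end{lemma}
\begin{proof}
For $h=z^{\bl}$ the sheaf is a sum of rank one sheaves with transition functions $z^j$, where $j=\pair{\alpha}{\bl}$ or $j=0$. The sections of such a summand on the affine scheme $\Sigma_\OO-D_1-D_2$ are $\bigoplus_i z^{\max(0,j+ki)}\OO t^i$. The polar parts along $D_2$ are $\OO t^i$ for $i<0$, and those along $D_1$ are $z^{j+ki}\OO t^i$ for $i\geq0$. The group $H^1$ is the cokernel of the map from sections to polar parts. As $|j|\leq k$, only $i=0$ contributes, and the length is $\max(0,-j)$. Summing over the roots gives the first formula.

For the second, let $E_0$ be the trivial bundle with action $\bm$. Consider on $\Sigma$ the invariant direct image of the pullback of $\ad E(-D_\infty)$. Modifying it along $D_1$ and $D_2$ gives a sheaf $\VV(E)$ which agrees with $\ad E^\flat(-D_1)$ for $z\neq\infty$ and restricts to $\VV_{nz^{\bm}}$. In the frames $\tau_1$ and $\tau_2$ these modifications are the same for $E$ and $E_0$. Hence
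\[ \chi(\VV(E_0))-\chi(\VV(E))=\dim\Har(E)^\Gamma . \]
On the other hand, $n_E$ is regular along $D_2$ for $z\neq0$, including $z=\infty$. So $\tau_1$ identifies $\VV(E)$ with $\VV(E_0)$ over $\PP^1-\{0\}$. Both sheaves are acyclic on the generic fiber, and their Euler characteristics are minus the lengths of their first higher direct images. The left hand side above is therefore $\ell(nz^{\bm})-\ell(z^{\bm})$.
\end{proof}

We recall how $\widehat G$ acts on determinant lines \cite{BL94,Fal03}. A lift $\hat h\in\widehat G$ of $h$ gives an isomorphism from the determinant line of an adjoint bundle to that of its modification by $h$ at $t=0$, and likewise at $t=\infty$. These isomorphisms are multiplicative, commute with each other and with rescaling of $t$, and are defined over any base ring. The center acts with weight $2h^\vee\sigma$, for a universal sign $\sigma$. For the standard lift of $h\in G[t]$ the isomorphism at $t=0$ is the tautological one.

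Starting from the canonical generator for $h=1$, each $\hat h\in\widehat G(F)$ thus gives a generator of $\mathcal D(h)\otimes F$. Let $\phi(\hat h)\in\Z$ be its valuation. Let $\widehat K_2=\widehat G(\OO)$, and let $\widehat K_1$ be the same group formed with the variable $s$ in place of $t$. Left multiplication by $\widehat K_2$ is a modification along $D_2$ defined over $\OO$, and right multiplication by $\widehat K_1$ is a modification along $D_1$ defined over $\OO$. Consequently,
\begin{equation}\label{Invariance}
\phi\text{ is constant on each double coset }\widehat K_2\,\hat h\,\widehat K_1 .
\end{equation}

\begin{proposition}\label{Label-Proposition}
The bijection of Proposition \ref{Bijection} takes $A^\lambda_\mu(\F)$ onto $C^\lambda_\mu$.
\end{proposition}
\begin{proof}
Let $E\in\mathcal A$ have label $\lambda=(k,\bl,l)$ and correspond to $n$. Suppose that $nz^\mu\in Kz^{\lambda'}K$ with $\lambda'=(k,\bl',l')$ dominant. We must show that $\lambda'=\lambda$.

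Conjugation by the loop rotation $z^{(k,0,0)}$ replaces $t$ by $s$, and the loop rotations in $K$ commute with $z^{\lambda'}$. Therefore
\begin{equation}\label{Double-Coset}
nz^{(0,\bm,m)}\in\widehat K_2\,z^{(0,\bl',l')}\,\widehat K_1 .
\end{equation}
In particular, off $D_1\cup D_2$ the bundle $E^\flat$ has frames $e_1,e_2$ on the two charts with $e_1=e_2z^{\bl'}$. Then $e_1x^{-\bl'}=e_2y^{\bl'}$ is a frame of $E$ on a punctured formal neighborhood of the origin, on which $\Gamma$ acts by $\bl'$. It extends over the origin, so $\bl'=\bl$.

Now apply $\phi$ to \eqref{Double-Coset}. By \eqref{Invariance},
\[ \ell(nz^{\bm})+2h^\vee\sigma m=\ell(z^{\bl})+2h^\vee\sigma l'. \]
Lemma \ref{Length-Lemma} turns this into
\[ \dim\Har(E)^\Gamma=\pair{2\bar\rho}{\bl-\bm}+2h^\vee\sigma(l'-m). \]
Comparing with Lemma \ref{Index-Lemma} we find that $l-m=\sigma(l'-m)$. To determine the sign take $\lambda'=\mu+(0,0,1)$. Then $\mu$ is a weight of $L(\lambda')$, so $C^{\lambda'}_\mu$ is nonempty for large $q$. If $\sigma=-1$, its elements would give bundles of charge $-k<0$, which is impossible. Hence $\sigma=1$ and $l'=l$.
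\end{proof}

\subsection{The Multiplicity Formula}

\begin{theorem}\label{Main-Theorem}
Let $G$ be simply connected and almost simple, and let $\lambda,\mu$ be dominant coweights of $\mathbf G$ of level $k\geq1$. Then the stalk $\IC(\UU^\lambda_\mu)_0$, taken to be zero if $\MM^\lambda_\mu$ is empty, is concentrated in even degrees and has dimension $\dim L(\lambda)_\mu$.
\end{theorem}
\begin{proof}
Put $d=\pair{\rho}{\lambda-\mu}$. By Lemma \ref{g-Lemma}, $A^\lambda_\mu$ is cut out of the space of framed vector bundles by equations defined over $\Z[1/k,e^{2\pi i/k}]$. Its reduction modulo a large prime has the same dimension and the same number of geometric components of that dimension, and its $\F_q$-points form the set $A^\lambda_\mu(\F_q)$ considered above. By Proposition \ref{Label-Proposition} and Theorem \ref{Coset-Theorem},
\[ |A^\lambda_\mu(\F_q)|=\dim L(\lambda)_\mu\cdot q^d+O(q^{d-1}) \]
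as $\F_q$ runs over the finite extensions of the residue field. If $\MM^\lambda_\mu$ is empty, the multiplicity is therefore zero. Otherwise $\dim\MM^\lambda_\mu=2d$ by Lemma \ref{Index-Lemma}, and the Lang--Weil estimate shows that $A^\lambda_\mu$ has exactly $\dim L(\lambda)_\mu$ components of dimension $d$. The theorem now follows from Lemma \ref{Attracting-Lemma} and Proposition \ref{Stalk-Proposition}.
\end{proof}

\begin{corollary}
The space $\MM^\lambda_\mu$ is nonempty if and only if $\mu\leq\lambda$.
\end{corollary}
\begin{proof}
The stalk of an intersection complex at a point of the variety is never zero. At positive level a dominant $\mu$ is a weight of $L(\lambda)$ if and only if $\mu\leq\lambda$ \cite[Chapter~12]{Kac90}.
\end{proof}

\section{Connectedness of the Moduli Spaces}
We return to the complex numbers and write $\MM=\MM^\lambda_\mu$. As in the case $k=1$ \cite{BFG06}, we fiber an open subset of $\MM$ over the configurations of its jumping lines. The line $x=0$ may be forced to jump to a high order, and we control it by restricting to its infinitesimal neighborhoods.

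\subsection{Restriction to Thickened Lines}
Let $\BB$ be the stack of $G$-bundles on $\PP^1$ framed at $\infty$. It is smooth and irreducible, and the nontrivial bundles form an irreducible divisor $\Theta$, which we give its reduced structure. A framed bundle $E$ of charge $a$ defines a map from the $x$-line to $\BB$, and $\Theta$ pulls back to a divisor $\theta(E)$ of degree $a$ on $\C$ \cite{BFG06,Fal03}.

For a $\Gamma$-stable finite subscheme $Z\subset\C$, let $\BB_Z$ be the stack of equivariant bundles on $Z\times\PP^1$ framed along $y=\infty$. We require the action $\bm$ on the framing and, if $0\in Z$, an action conjugate to $\bl$ at the origin.

\begin{lemma}\label{Restriction-Lemma}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The restriction map $\MM\to\BB_Z$ is smooth.
\item The stack $\BB_Z$ is irreducible. If $Z'\subset Z$ have the same support, then $\BB_Z\to\BB_{Z'}$ is smooth with irreducible fibers.
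\item There is an $n>a$ with the following property. If $Z$ contains each jumping line of $E,E'\in\MM$ with multiplicity $n$, and $E,E'$ have isomorphic images in $\BB_Z$, then $E=E'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Source and target are smooth. The cokernel of the differential lies in the group $H^2(S,\ad E(-D_\infty-Z\times\PP^1))$, which is dual to $H^0(S,\ad E\otimes\OO(\deg Z-1,-1))$. This vanishes because $E$ is trivial on a generic vertical line.

(ii) Extending a bundle over one more infinitesimal neighborhood of a curve is unobstructed, and the extensions form a homogeneous space under the invariant part of an $H^1$. This gives the second statement and reduces the first to a single reduced orbit. For a free orbit $\BB_Z=\BB$. For $Z=\{0\}$ a smooth equivariant bundle is given by a clutching function $g\colon S^1\to G$ with $g(\gamma^{-1}y)=\bm(\gamma)g(y)\bl(\gamma)^{-1}$. Such a function is the same as a path in $G$ whose end point is determined by its starting point. As $G$ is connected and simply connected, any two are homotopic. Any two points of $\BB_Z$ are thus invariant $\bar\partial$-operators on one framed bundle, and the complex line through them connects them. The smooth stack $\BB_Z$ is connected and hence irreducible.

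(iii) Let $H=\mathcal Hom(V_E,V_{E'})$ and let $p$ be the projection to the $x$-line. The sheaf $R^1p_*H(0,-1)$ is supported on the jumping lines. Its length is $c_2(H)$, which depends only on $a$. Take $n$ larger than this length and $a$. The obstruction to extending the identity on $y=\infty$ to a section of $H$ is a section of this sheaf. Since $R^1p_*$ commutes with base change, the hypothesis says that the obstruction vanishes modulo the $n$'th power of the maximal ideal at each point. So it is zero. The resulting homomorphism has determinant $1$, and it takes the frame $\tau_1$ of $E$ to that of $E'$. It is therefore an isomorphism of framed $G$-bundles.
\end{proof}

\subsection{The Generic Jumping Divisor}

\begin{theorem}\label{Connected-Theorem}
For all $G$, $k$, $\lambda$ and $\mu$ the space $\MM^\lambda_\mu$ is connected or empty.
\end{theorem}
\begin{proof}
Suppose that $\MM$ is nonempty, and let $a_0$ be the smallest multiplicity of $0$ in $\theta(E)$ for $E\in\MM$. Fix $n$ as in Lemma \ref{Restriction-Lemma}. The condition that the multiplicity is at most $a_0$ defines a nonempty open substack of the irreducible stack $\BB_{n\cdot0}$. By part (i) of the lemma its preimage is dense in $\MM$.

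For $x_1\neq0$ the stack $\BB_{j\cdot\Gamma x_1}$ is the stack of jets of length $j$ in $\BB$. The jets based in $\Theta$ form an irreducible divisor. For $j\geq2$ those transverse to $\Theta$ form a nonempty open part of it, since $\Theta$ is reduced. By part (i), the bundles for which $x_1$ is a multiple point of $\theta(E)$ thus have codimension at least $2$ in $\MM$. Letting $x_1$ vary, we find a dense open subset $\MM^\circ\subset\MM$ on which
\[ \theta(E)=a_0\cdot0+\Gamma x_1+\cdots+\Gamma x_r,\qquad r=(a-a_0)/k, \]
with distinct orbits $\Gamma x_i\subset\C^*$.

Consider the map from $\MM^\circ$ to the irreducible space of configurations of $r$ such orbits. By part (i), the first order deformations of $E$ on the lines $x=x_i$ may be prescribed independently, and a deformation transverse to $\Theta$ moves $x_i$. The map is therefore a submersion, and in particular open.

Fix a configuration and put $Z=n(0+\Gamma x_1+\cdots+\Gamma x_r)$. Let $\mathcal C\subset\BB_Z$ be the locally closed substack on which the multiplicities are exactly $a_0,1,\dots,1$. It is a product of the irreducible stacks considered above. As $\theta(E)$ has degree $a$, the fiber over our configuration is precisely the preimage of $\mathcal C$ in $\MM$. Its map to $\mathcal C$ is open by part (i) and injective by part (iii), so the fiber is irreducible or empty. An open map with irreducible target and irreducible or empty fibers has irreducible source. Hence $\MM^\circ$ is irreducible, and so is $\MM$.
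\end{proof}

\begin{remark}
This section only uses that $\Gamma$ acts faithfully on each coordinate. The same proof shows that the framed $G$-instantons with given charge and flat limits form a connected space over the cylinder on any lens space.
\end{remark}

\appendix

\section{A Disconnected Moduli Space over the Binary Polyhedral Spaces}
The following example shows that Theorem \ref{Connected-Theorem} characterizes the cyclic subgroups of $\om{SU}(2)$. It is modeled on the two-branched singularities in nilpotent orbit closures found by Kraft and Procesi \cite{KP82}. Here we frame bundles along the line at infinity in $\PP^2$, on which $\Gamma$ acts.

\begin{proposition}
Let $\Gamma\subset\om{SU}(2)$ be finite and non-cyclic, and let $G=\om{Sp}_8(\C)$. The space of equivariant framed $G$-bundles of charge $4$, with the representation $4Q$ at infinity and $2Q\otimes Q$ at the origin, is disconnected.
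\end{proposition}
\begin{proof}
The representation $Q$ is irreducible and symplectic, so the framing space is $V=Q\otimes\C^4$ with $\C^4$ orthogonal. The index equation for the associated vector bundle reads $(2-Q)\Har=4Q-2Q\otimes Q$, and $\dim\Har=4$. Its unique solution is $\Har=Q\otimes\C^2$. In the ADHM description of symplectic bundles \cite{Don84}, $\Har$ is orthogonal and $J=I^*$, so $\C^2$ is symplectic. The element $-1\in\Gamma$ acts by $-1$ on both $Q$ and $\Har$, which forces $B_1=B_2=0$. By Schur's lemma $I=1\otimes\iota$ for a linear map $\iota\colon\C^4\to\C^2$. The ADHM equation is $\iota\iota^*=0$, and the data define a bundle exactly when $\iota$ is surjective. Taking the kernel of $\iota$ therefore maps the moduli space onto the variety of isotropic planes in $\C^4$, which has two components.
\end{proof}

\end{document}
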